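\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Additivity fails for Pauli and Weyl channels]{Stabilizer states and the failure of additivity for Pauli and Weyl channels}
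\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Weyl channel on $L^2(A)$, where $A$ is a finite Abelian group, applies a random phase space shift. For $A=\bZ_2^n$ these are the Pauli channels. We show that the minimum output entropy and the Holevo information are not additive in this class. The violation occurs on every sufficiently large group, tends to infinity with the order of the group, and holds simultaneously for all R\'enyi orders $0\leq p\leq 10/9$. We also prove that there are Pauli channels with arbitrarily small Holevo information and arbitrarily large classical capacity. The entangled inputs responsible for these effects are stabilizer states on two uses of the channel.
\end{abstract}

\subjclass[2010]{81P45, 81S30, 43A25}
\keywords{Pauli channels, Weyl-Heisenberg operators, stabilizer states, minimum output entropy, classical capacity}

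\maketitle

\section{Introduction and discussion of the main results}

Let $A$ be a finite Abelian group of order $N$, let $\hA$ be its dual, and let $\cH=L^2(A)$ with the counting measure. The points $z=(x,\xi)$ of the phase space $V=A\times\hA$ act on $\cH$ through the Weyl-Heisenberg operators
\[
W(x,\xi)\psi(y)=\xi(y)\psi(y-x)\qquad y\in A.
\]
The \emph{Weyl channel} associated with a probability measure $\mu$ on $V$ is
\[
\Phi_\mu(\rho)=\sum_{z\in V}\mu(z)\,W(z)\rho W(z)^\dagger.
\]
Compositions and tensor products of Weyl channels are again Weyl channels.

\begin{example}
For $A=\bZ_2^n$ the operators $W(z)$ are, up to phases, the Pauli strings on $n$ qubits. Hence $\Phi_\mu$ is a general \emph{Pauli channel}, the standard noise model of quantum error correction. For $A=\bZ_d$ one obtains the discrete Weyl channels of one qudit, among them the depolarizing channel.
\end{example}

Let $S_p(\rho)=(1-p)^{-1}\log\Tr\rho^p$ be the R\'enyi entropy, so that $S_0$ is the logarithm of the rank and $S=S_1$ is the von Neumann entropy. The minimum output entropy and the Holevo information of a channel are
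\[
S_p^{\min}(\Phi)=\min_{\|\psi\|=1}S_p\big(\Phi(\proj{\psi})\big),\qquad
\chi(\Phi)=\max\Big[S\Big(\sum_i t_i\Phi(\rho_i)\Big)-\sum_i t_iS(\Phi(\rho_i))\Big],
\]
the maximum being over all ensembles of states. The quantity $\chi(\Phi)$ is the best rate of classical communication with unentangled codewords, and the classical capacity is $C(\Phi)=\sup_n\chi(\Phi^{\otimes n})/n$ \cite{holevo98,sw97}. For a Weyl channel,
\begin{equation}\label{eq chi}
\chi(\Phi)=\log N-S_1^{\min}(\Phi),
\end{equation}
as one sees from the uniform ensemble of the vectors $W(z)\psi$, with $\psi$ a minimizer. The \emph{additivity problem} asks whether the nonnegative number
\[
\operatorname{gap}_p(\Phi,\Phi')=S_p^{\min}(\Phi)+S_p^{\min}(\Phi')-S_p^{\min}(\Phi\otimes\Phi')
\]
always vanishes. A positive answer for Weyl channels and $p=1$ would make \eqref{eq chi} a formula for their capacity.

For general channels the answer is negative. This was shown for $p>1$ in \cite{hw08}, for $p$ near $0$ in \cite{chlmw08}, and for $p=1$ by Hastings \cite{hastings09}; see also \cite{asw11}. Violations approaching $\log2$ were obtained in \cite{bcn16}. These examples come from Haar-random unitaries or subspaces, or from special constructions, and are not Weyl channels.

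Inside the Weyl class the known results point the other way. Additivity at $p=1$ holds for all one-qubit Pauli channels \cite{king02}, for the depolarizing channel \cite{king03}, for entanglement-breaking channels \cite{shor02}, and for a further family of Weyl channels \cite{amosov20}. The case $p=2$ is studied in \cite{fh05}. Additivity also holds for the Euclidean counterpart, the bosonic channel with isotropic Gaussian displacement noise \cite{ghg15}. To our knowledge, the problem for general Pauli and Weyl channels has remained open. In this note we settle it in the negative.

\subsection{Minimum output entropy}
Our first result gives a violation of almost one bit on every large group.

\begin{theorem}\label{teo onebit}
There are absolute constants $C_0,N_0$ with the following property. On every finite Abelian group $A$ of order $N\geq N_0$ there are Weyl channels $\Phi,\Phi'$ such that
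\[
\operatorname{gap}_p(\Phi,\Phi')\geq\log 2-C_0(\log N)^{-1/10}\qquad 0\leq p\leq 10/9.
\]
If $A=\bZ_2^n$ one can take $\Phi'=\Phi$.
\end{theorem}

At the cost of a much larger threshold, $\log 2$ can be replaced by any number.

\begin{theorem}\label{teo unbounded}
For every $g>0$ there is $N_g$ such that, on every finite Abelian group $A$ of order at least $N_g$, there are Weyl channels $\Phi,\Phi'$ with
\[
\operatorname{gap}_p(\Phi,\Phi')\geq g\qquad 0\leq p\leq 10/9.
\]
If $A=\bZ_2^n$ one can take $\Phi'=\Phi$.
\end{theorem}

In particular, both results apply to a single qudit of large prime dimension.

\subsection{Classical capacity}
The next result shows that no function of the Holevo information bounds the capacity of a Pauli channel.

\begin{theorem}\label{teo capacity}
Let $B$ be a nontrivial finite Abelian group, for instance $B=\bZ_2$. For every $\epsilon>0$ there are $n\geq1$ and a Weyl channel $\Phi$ on $L^2(B^n)$ such that
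\[
\chi(\Phi)\leq\epsilon,\qquad C(\Phi)\geq\tfrac12\chi(\Phi\otimes\Phi)\geq\frac1{2\epsilon}.
\]
The lower bound on $\chi(\Phi\otimes\Phi)$ is achieved by an ensemble of stabilizer states.
\end{theorem}

We claim no priority for large violations among general channels. The point of Theorems \ref{teo unbounded} and \ref{teo capacity} is that they occur for Weyl channels.

\subsection{The role of stabilizer states}
Our starting point is Nicola's solution of the Wehrl problem on Abelian groups \cite{nicola24}. It rests on the function
\[
f_\psi(z)=|\langle\psi|W(z)|\psi\rangle|^2\qquad z\in V,\ \|\psi\|=1.
\]
This function is bounded by $1$ and has total mass $N$. It is the indicator of a maximal isotropic subgroup $K$ exactly when $\psi$ is a stabilizer state, that is, when its wave function is a multiple of a translated subcharacter of second degree \cite[Theorems 1.4 and 1.5, Proposition 3.4]{nicola24}.

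Channels are not considered in \cite{nicola24}, but this picture applies to them. A stabilizer input registers a shift only modulo $K$, so the output spectrum is the image of $\mu$ in $V/K$. For two channel uses we choose $K$ so that only the sum $z+z'$ of the two errors is registered. Since $V$ is Abelian, $k$ equally likely errors produce at most $k(k+1)/2$ sums, and one bit of entropy disappears.

The main work is to show that, for $k$ random errors, no input to a single use saves a comparable amount. Here we use the two constraints on $f_\psi$ above, together with the fact that $f_\psi$ is its own symplectic Fourier transform, a special case of \cite[Proposition 6.2]{nicola24}.

Several other ideas are borrowed. A maximally entangled input is used in \cite{hw08,hastings09}, where the channel is paired with its complex conjugate and only the $k$ diagonal pairs of errors coincide. We pair it with the channel having transposed Kraus operators, and then almost all pairs coincide in twos. Net arguments for random unitary channels appear in \cite{hlsw04}, and small-bias sets of Pauli operators in \cite{as04}. Lemma \ref{lem cover} is an instance of Maurey's empirical method \cite{pisier81}. Products of several factors are used to produce a violation in \cite{cy22}, in an infinite-dimensional setting. Classical flags are standard in reductions between additivity problems \cite{shor04}.

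\section{Tools from harmonic analysis}

\subsection{Notation}
Logarithms are natural, $\#E$ is the cardinality of $E$, and we fix
\[
q=10/9.
\]
For a $k\times k$ matrix we use the \emph{normalized} Schatten norms $\|X\|_p=(k^{-1}\Tr|X|^p)^{1/p}$. They increase with $p$ and satisfy H\"older's inequality.

The product $W(z)W(w)$ equals $W(z+w)$ up to a phase, and
\[
W(z)W(w)=\sigma(z,w)W(w)W(z),\qquad \sigma((x,\xi),(y,\eta))=\xi(y)\overline{\eta(x)}.
\]
The functions $\sigma(\cdot,w)$, $w\in V$, are the $N^2$ characters of $V$. We set $\widehat\mu(w)=\sum_z\mu(z)\sigma(z,w)$. The operators $N^{-1/2}W(w)$ form an orthonormal basis for the Hilbert-Schmidt inner product.

We use Hoeffding's inequality in the following form. If $X_1,\dots,X_s$ are independent with values in $[-1,1]$, then $\bP(|\sum_a(X_a-\bE X_a)|\geq t)\leq2e^{-t^2/(2s)}$.

\subsection{The ambiguity function}
For a density operator $\rho$ let $c_\rho(w)=\Tr(W(w)^\dagger\rho)$. Thus $f_\psi=|c_\rho|^2$ when $\rho=\proj\psi$.

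\begin{lemma}\label{lem identities}
For every density operator $\rho$ and every probability measure $\mu$ on $V$,
\begin{equation}\label{eq purity}
\Tr\rho^2=\frac1N\sum_w|c_\rho(w)|^2,\qquad \Tr\Phi_\mu(\rho)^2=\frac1N\sum_w|c_\rho(w)|^2|\widehat\mu(w)|^2.
\end{equation}
For every unit vector $\psi$,
\begin{equation}\label{eq selfdual}
\sum_wf_\psi(w)=N,\qquad f_\psi(z)=\frac1N\sum_wf_\psi(w)\sigma(z,w).
\end{equation}
\end{lemma}
\begin{proof}
We have $\rho=N^{-1}\sum_wc_\rho(w)W(w)$, and conjugation by $W(z)$ multiplies the coefficient of $W(w)$ by $\sigma(z,w)$. Parseval's identity gives \eqref{eq purity}. For $\rho=\proj\psi$ it gives \eqref{eq selfdual} as well, because $f_\psi(z)=\Tr(\rho W(z)\rho W(z)^\dagger)$.
\end{proof}

By \eqref{eq selfdual}, $f_\psi$ is an average of characters. Consequently, its large values can be described by little information.

\begin{lemma}\label{lem cover}
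Let $N\geq3$ and $0<\eta<1$. There is a family $\cF$ of functions of the form $f_\phi$, with $\log\#\cF\leq202\,\eta^{-2}(\log N)^2$, such that for every unit vector $\psi$ some $g\in\cF$ satisfies
\[
f_\psi\leq2g+\min\{f_\psi,\eta\}\qquad\text{on }V.
\]
\end{lemma}
\begin{proof}
Let $s=\lceil100\eta^{-2}\log N\rceil$. Given $\psi$, draw $w_1,\dots,w_s$ independently from the probability measure $f_\psi/N$. By \eqref{eq selfdual} and Hoeffding's inequality, the bound
\[
\max_{z\in V}\Big|f_\psi(z)-\frac1s\sum_{a=1}^s\operatorname{Re}\sigma(z,w_a)\Big|\leq\frac\eta4
\]
fails with probability at most $2N^2e^{-s\eta^2/32}<1$. Assign to $\psi$ one tuple for which it holds. This divides the unit vectors into at most $N^{2s}$ classes. Let $\cF$ contain the function $f_\phi$ of one representative $\phi$ of each class.

If $g\in\cF$ represents the class of $\psi$, then $|f_\psi-g|\leq\eta/2$ everywhere. Hence $f_\psi\leq2g$ wherever $f_\psi\geq\eta$.
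\end{proof}

\subsection{Gram matrices}
A \emph{list} is a finite sequence $Z=(z_1,\dots,z_k)$ in $V$, with repetitions allowed. We write $\Phi_Z$ for the Weyl channel which applies $W(z_i)$ with $i$ uniformly distributed, and $Z+Z$ for the set of the sums $z_i+z_j$.

\begin{definition}
For an operator $X$ on $\cH$, define the $k\times k$ matrices
\[
\Gamma_Z(X)=\big(\Tr(W(z_i)XW(z_j)^\dagger)\big)_{i,j},\qquad \Delta_Z(X)=\Gamma_Z(X)-(\Tr X)I.
\]
We set $\delta_p(Z)=\max_{\|\psi\|=1}\|\Delta_Z(\proj\psi)\|_p$ and $\delta(Z)=\delta_q(Z)$.
\end{definition}

By the spectral theorem,
\begin{equation}\label{eq hermitian}
\|\Delta_Z(X)\|_p\leq\delta_p(Z)\Tr|X|\qquad\text{if }X=X^\dagger.
\end{equation}
For general $X$ the same holds with an extra factor $2$.

The matrix $G=\Gamma_Z(\proj\psi)$ is a Gram matrix of the vectors $W(z_i)\psi$. It is therefore nonnegative, has unit diagonal, and satisfies $|G_{ij}|^2=f_\psi(z_j-z_i)$. Moreover $G/k$ and $\Phi_Z(\proj\psi)$ have the same nonzero eigenvalues. Hence
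\[
S_q(\Phi_Z(\proj\psi))=\log k-10\log\|G\|_q,\qquad \|G\|_q\leq1+\delta(Z).
\]
Since $S_p$ is nonincreasing in $p$, we obtain
\begin{equation}\label{eq single}
S_p^{\min}(\Phi_Z)\geq\log k-10\,\delta(Z)\qquad 0\leq p\leq q.
\end{equation}

\subsection{A stabilizer state for two channel uses}
For $z=(x,\xi)$ let $z^*=(-x,\xi)$, and let $Z^*=(z_1^*,\dots,z_k^*)$. Note that $Z^*=Z$ if $A=\bZ_2^n$. The antiunitary involution $J\psi(y)=\overline{\psi(-y)}$ satisfies $JW(z)J=W(z^*)$, so that
\begin{equation}\label{eq star}
\delta(Z^*)=\delta(Z).
\end{equation}

Let $\Omega\in L^2(A\times A)$ be $N^{-1/2}$ times the indicator of the diagonal subgroup. This is a stabilizer state, and its maximal isotropic subgroup consists of the pairs $(z,-z^*)$.

\begin{proposition}\label{pro criterion}
For every list $Z$ of length $k$, the state $(\Phi_Z\otimes\Phi_{Z^*})(\proj\Omega)$ has rank at most $\#(Z+Z)$. Consequently,
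\[
\operatorname{gap}_p(\Phi_Z,\Phi_{Z^*})\geq\log\frac{k^2}{\#(Z+Z)}-20\,\delta(Z)\qquad0\leq p\leq q.
\]
\end{proposition}
\begin{proof}
Let $z=(x,\xi)$ and $w=(x',\xi')$. The wave function of $(W(z)\otimes W(w^*))\Omega$ at $(y,y')$ equals $N^{-1/2}\xi(y)\xi'(y')$ if $y-y'=x+x'$, and vanishes otherwise. Thus
\[
(W(z)\otimes W(w^*))\Omega=\overline{\xi'(x+x')}\,(W(z+w)\otimes I)\Omega.
\]
This proves the rank bound. The second claim follows from \eqref{eq single}, \eqref{eq star} and $S_p\leq S_0$.
\end{proof}

\section{Random Weyl channels}

In this section we prove Theorem \ref{teo onebit}. The key step is to find many shifts which make \emph{every} vector nearly orthogonal to its shifted copies, in the averaged sense measured by $\delta$.

\begin{proposition}\label{pro random}
There are absolute constants $C_1,N_0$ such that every finite Abelian group of order $N\geq N_0$ admits a list $Z$ of length $k=\lfloor N(\log N)^{-1/2}\rfloor$ with
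\[
\delta(Z)\leq C_1(\log N)^{-1/10}.
\]
\end{proposition}

We first record an elementary fact, which allows us to ignore a small proportion of the rows of a Gram matrix.

\begin{lemma}\label{lem rows}
Let $G\geq0$ be a $k\times k$ matrix with unit diagonal and let $0<\theta\leq1$. If
\[
\sum_{j=1}^k\min\Big\{1,\sum_{i<j}|G_{ij}|^2\Big\}\leq\theta k,
\]
then $\|G-I\|_1\leq5\sqrt\theta$.
\end{lemma}
\begin{proof}
Let $P$ be the coordinate projection onto the indices $j$ with $\sum_{i<j}|G_{ij}|^2<1$, and let $Q=I-P$. The hypothesis gives $\|Q\|_1\leq\theta$ and $\|PGP-P\|_2^2\leq2\theta$. Since $G$ has unit diagonal,
\[
\|GQ\|_1=\|QG\|_1\leq\|QG^{1/2}\|_2\|G^{1/2}\|_2\leq\sqrt\theta.
\]
Now write $G-I=QG+PGQ+(PGP-P)-Q$. We obtain $\|G-I\|_1\leq2\sqrt\theta+\sqrt{2\theta}+\theta\leq5\sqrt\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro random}]
Set
\[
L=\log N,\qquad\kappa=L^{-1/2},\qquad\eta=N^{-1/4},
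\]
and take $N$ large, so that $\kappa N/2\leq k\leq\kappa N$. Let $z_1,\dots,z_k$ be independent and uniform in $V$. For $u:V\to[0,\infty)$ define
\[
R_j(u)=\sum_{i<j}u(z_j-z_i),\qquad T(u)=\sum_{j=1}^k\min\{1,R_j(u)\}.
\]
The functional $T$ is monotone and subadditive.

Let $\cF$ be as in Lemma \ref{lem cover}. Let $\mathcal N$ be a $1/4$-net of the unit sphere of $\cH$ with $\#\mathcal N\leq9^{2N}$, which exists by the usual volume argument. We show that three events hold with probability tending to $1$ as $N\to\infty$, uniformly in $A$.

\smallskip
\emph{Step 1: character sums.} For $0\leq j\leq k$ let $E_j$ be the event that
\[
\Big|\sum_{i\leq j}\sigma(z_i,w)\Big|^2\leq16kL\qquad\text{for all }w\neq0.
\]
Fix $j$ and $w\neq0$. By Hoeffding's inequality for the real and imaginary parts, this bound fails with probability at most $4N^{-4}$. Hence all the $E_j$ hold with probability at least $1-4/N$.

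\smallskip
\emph{Step 2: large values.} Fix $g\in\cF$. By \eqref{eq selfdual}, the mean of $g$ on $V$ is $1/N$. So the conditional expectation of $R_j(g)$ given $z_1,\dots,z_{j-1}$ is at most $\kappa$. Since $e^t\leq1+2t$ on $[0,1]$, successive conditioning gives $\bE e^{T(g)}\leq e^{2\kappa k}$. Therefore
\[
\bP(T(g)>3\kappa k)\leq e^{-\kappa k}\leq e^{-N/(2L)}.
\]
On the other hand, $\log\#\cF\leq202\sqrt N L^2$. Thus, with probability tending to $1$,
\begin{equation}\label{eq heavy}
T(g)\leq3\kappa k\qquad\text{for all }g\in\cF.
\end{equation}

\smallskip
\emph{Step 3: small values.} Fix $\psi\in\mathcal N$ and let $h=\min\{f_\psi,\eta\}$. The means of $h$ and $h^2$ on $V$ are at most $1/N$ and $\eta/N$, respectively.

Condition on values of $z_1,\dots,z_{j-1}$ for which $E_{j-1}$ holds, and consider the function $z\mapsto\sum_{i<j}h(z-z_i)$. Its mean is at most $\kappa$. Its Fourier coefficients are those of $h$ multiplied by $\sum_{i<j}\overline{\sigma(z_i,w)}$. By Parseval's identity, its variance is at most $16kL\eta/N\leq16\kappa L\eta$. Chebyshev's inequality shows that the event
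\[
B_j=E_{j-1}\cap\{R_j(h)>2\kappa\}
\]
satisfies, for large $N$,
\[
\bP(B_j\mid z_1,\dots,z_{j-1})\leq\frac{16L\eta}{\kappa}\leq N^{-1/5}.
\]
Hence any $b$ prescribed events $B_j$ occur together with probability at most $N^{-b/5}$. Take $b=\lceil30N/L\rceil$. The probability that at least $b$ of the events $B_j$ occur is then at most $2^ke^{-6N}$.

Since $2\cdot81<e^6$, we can take a union bound over $\mathcal N$. Together with Step 1, this shows that, with probability tending to $1$,
\begin{equation}\label{eq light}
T(\min\{f_\psi,\eta\})\leq2\kappa k+\frac{30N}{L}\leq62\kappa k\qquad\text{for all }\psi\in\mathcal N.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Fix a list $Z$ for which $E_k$, \eqref{eq heavy} and \eqref{eq light} hold. By Lemma \ref{lem cover}, $T(f_\psi)\leq68\kappa k$ for every $\psi\in\mathcal N$. Lemma \ref{lem rows} then gives
\[
\|\Delta_Z(\proj\psi)\|_1\leq5\sqrt{68\kappa}\qquad\psi\in\mathcal N.
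\]
Every unit vector $\phi$ is within $1/4$ of some $\psi\in\mathcal N$, and then $\proj\phi-\proj\psi$ has trace norm at most $1/2$. By \eqref{eq hermitian}, $\delta_1(Z)\leq5\sqrt{68\kappa}+\delta_1(Z)/2$. Therefore
\[
\delta_1(Z)\leq10\sqrt{68}\,L^{-1/4}.
\]

Next, let $\psi$ be any unit vector and $G=\Gamma_Z(\proj\psi)$. By \eqref{eq purity}, \eqref{eq selfdual} and $E_k$,
\[
\|G\|_2^2=k\Tr\Phi_Z(\proj\psi)^2=\frac1{kN}\sum_wf_\psi(w)\Big|\sum_{i\leq k}\sigma(z_i,w)\Big|^2\leq\frac kN+16L.
\]
As $\|G-I\|_2^2=\|G\|_2^2-1$, we get $\delta_2(Z)\leq4L^{1/2}$. Finally, $1/q=4/5+1/10$, so H\"older's inequality yields
\[
\delta(Z)\leq\delta_1(Z)^{4/5}\delta_2(Z)^{1/5}\leq C_1L^{-1/5+1/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo onebit}]
Take $Z$ from Proposition \ref{pro random}, and let $\Phi=\Phi_Z$ and $\Phi'=\Phi_{Z^*}$. Since $z_i+z_j=z_j+z_i$, we have $\#(Z+Z)\leq k(k+1)/2$. By Proposition \ref{pro criterion}, the gap is at least $\log2-1/k-20\,\delta(Z)$ for every $p\in[0,q]$.
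\end{proof}

\section{Unbounded violations}

In this section we prove Theorem \ref{teo unbounded}. We first accumulate the gains of several lists of very different sizes. We then transfer the result to cyclic groups.

\subsection{Products of lists}
Let $Z$ and $Z'$ be lists for groups $A$ and $A'$, of lengths $k$ and $k'$. We write $Z\times Z'$ for the list of the $kk'$ pairs $(z_i,z'_a)$ in the phase space of $A\times A'$.

\begin{lemma}\label{lem product}
We have $\delta(Z\times Z')\leq\delta(Z)+2k^2\delta(Z')$.
\end{lemma}
\begin{proof}
Let $\Psi\in L^2(A)\otimes L^2(A')$ be a unit vector, with reduced state $\rho$ on $L^2(A)$. Set
\[
X_{ij}=\Tr_{L^2(A)}\big[(W(z_i)\otimes I)\proj\Psi(W(z_j)\otimes I)^\dagger\big].
\]
Then $\Tr|X_{ij}|\leq1$ and $\Tr X_{ij}=\Gamma_Z(\rho)_{ij}$. The $(i,j)$ block of $\Gamma_{Z\times Z'}(\proj\Psi)$ is $\Gamma_{Z'}(X_{ij})$. Hence, with $e_{ij}$ the matrix units,
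\[
\Delta_{Z\times Z'}(\proj\Psi)=\Delta_Z(\rho)\otimes I+\sum_{i,j}e_{ij}\otimes\Delta_{Z'}(X_{ij}).
\]
We conclude by the triangle inequality, using $\|e_{ij}\|_q\leq1$ and \eqref{eq hermitian} with its version for general operators.
\end{proof}

\begin{corollary}\label{cor product}
Let $B$ be a nontrivial finite Abelian group and let $m\geq1$. For some $n$, the group $B^n$ admits a list $Z=Z_1\times\dots\times Z_m$ of length $k\leq\#B^n$, with factors of lengths $k_l\geq3$, such that
\[
\delta(Z)\leq1,\qquad\#(Z+Z)\leq(2/3)^mk^2.
\]
\end{corollary}
\begin{proof}
Choose $Z_1,\dots,Z_m$ in turn from Proposition \ref{pro random}, on powers of $B$ so large that $k_l\geq3$ and $2(k_1\cdots k_{l-1})^2\delta(Z_l)\leq1/m$. Lemma \ref{lem product} gives $\delta(Z)\leq1$. Moreover,
\begin{equation}\label{eq sumset}
\#(Z+Z)\leq\prod_{l=1}^m\frac{k_l(k_l+1)}2\leq(2/3)^mk^2.\qedhere
\end{equation}
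\end{proof}

\subsection{Passing to cyclic groups}
Fix $m$, and let $Z$ be given by Corollary \ref{cor product} for $B=\bZ_2$. Regard the entries of $Z_1,\dots,Z_m$ as points $z_a$ of the phase space of $\bZ_2^n$, indexed by the pairs $a=(l,i)$ with $1\leq i\leq k_l$. Put $W_a=W(z_a)$ and $\sigma_{ab}=\sigma(z_a,z_b)$.

For any family of operators $U_a$ and any $\mathbf i=(i_1,\dots,i_m)$, write $U_{\mathbf i}=U_{(1,i_1)}\cdots U_{(m,i_m)}$. Thus the $W_{\mathbf i}$ are the Weyl-Heisenberg operators of the list $Z$.

The next lemma, a form of Fell's absorption principle, says that the bound on $\delta(Z)$ depends only on the commutation relations.

\begin{lemma}\label{lem fell}
Let $U_a$ be unitaries on a Hilbert space, with $U_aU_b=\sigma_{ab}U_bU_a$ for all $a,b$. For every unit vector $\phi$, the matrix $G=(\langle U_{\mathbf j}\phi|U_{\mathbf i}\phi\rangle)_{\mathbf i,\mathbf j}$ satisfies $\|G-I\|_q\leq\delta(Z)$.
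\end{lemma}
\begin{proof}
The unitaries $Y_a=U_a\otimes\overline{W_a}$ commute, where the bar denotes entrywise conjugation. Since $(\overline{W_a}\otimes W_a)\Omega=\Omega$,
\[
(Y_{\mathbf i}\otimes W_{\mathbf i})(\phi\otimes\Omega)=U_{\mathbf i}\phi\otimes\Omega.
\]
By the spectral theorem, we may realize the $Y_a$ as multiplications by unimodular functions $y_a(t)$ on some space $L^2(\nu)$. Then $\phi\otimes\Omega$ becomes a function $t\mapsto\psi_t\in L^2(\bZ_2^n)$ with $\int\|\psi_t\|^2d\nu(t)=1$. Let $D_t$ be the diagonal unitary matrix with entries $y_{\mathbf i}(t)$. We have
\[
G-I=\int D_t\,\Delta_Z(\proj{\psi_t})\,D_t^\dagger\,d\nu(t),
\]
and the claim follows from \eqref{eq hermitian}.
\end{proof}

\begin{proposition}\label{pro cyclic}
For all sufficiently large $d$, depending on $m$, the group $\bZ_d$ admits a list $Z^{(d)}$ of length $k$ with $\delta(Z^{(d)})\leq2$ and $\#(Z^{(d)}+Z^{(d)})\leq(2/3)^mk^2$.
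\end{proposition}
\begin{proof}
Order the indices $a$, and let $w_a=(x_a,\xi_a)$ be independent and uniform in the phase space $\bZ_d^2$. Let $(c_{ab})$ be a nonzero antisymmetric integer matrix. Averaging over the $\xi_a$ first, we find
\[
\bE\prod_{a<b}\sigma(w_a,w_b)^{c_{ab}}=\bP\Big(\sum_bc_{ab}x_b\equiv0\ (\mathrm{mod}\ d)\ \text{for all }a\Big)\leq\frac{\max|c_{ab}|}d.
\]
By Weyl's criterion, the law of $(\sigma(w_a,w_b))_{a<b}$ converges to the Haar measure of the torus as $d\to\infty$. We can therefore choose points $w_a^{(d)}$ with $\sigma(w_a^{(d)},w_b^{(d)})\to\sigma_{ab}$ for all $a,b$.

Let $Z^{(d)}$ be the list of the sums $w^{(d)}_{(1,i_1)}+\dots+w^{(d)}_{(m,i_m)}$. The counting in \eqref{eq sumset} applies to it unchanged.

Suppose that $\delta(Z^{(d)})>2$ for infinitely many $d$, and for these $d$ choose unit vectors $\psi_d$ attaining the maximum. Form the Hilbert space ultraproduct of the spaces $L^2(\bZ_d)$ along a free ultrafilter on this set of integers. The vectors $\psi_d$ define a unit vector $\phi$, and the operators $W(w_a^{(d)})$ define unitaries $U_a$ which satisfy $U_aU_b=\sigma_{ab}U_bU_a$ exactly.

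The matrix $G$ of Lemma \ref{lem fell} is the limit, along the ultrafilter, of the matrices $\Gamma_{Z^{(d)}}(\proj{\psi_d})$ conjugated by diagonal unitaries. Hence $\|G-I\|_q\geq2$, which contradicts $\delta(Z)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo unbounded}]
Choose $m$ with $m\log(3/2)\geq g+40$, and let $d_0$ be the threshold in Proposition \ref{pro cyclic}. Write $A$ as a product of cyclic groups. If $\#A$ is large enough, one of two things happens. Either some factor has order at least $d_0$, or some $B=\bZ_d$ with $2\leq d<d_0$ occurs as many times as Corollary \ref{cor product} requires.

In both cases $A=A_1\times A_2$, where $A_1$ admits a list $Z$, of some length $k$, with $\delta(Z)\leq2$ and $\#(Z+Z)\leq(2/3)^mk^2$. The one-term list $(0)$ for $A_2$ has $\delta=0$. By Lemma \ref{lem product}, the list $Z\times(0)$ for $A$ satisfies the same two bounds. Proposition \ref{pro criterion} now gives a gap of at least $m\log(3/2)-40\geq g$.
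\end{proof}

\section{The classical capacity}

In this section we prove Theorem \ref{teo capacity}. We add just enough noise to make every output of a single use almost maximally mixed. The rank deficiency for two uses survives this operation.

For a state $\rho$ in dimension $N$ let $D(\rho)=\log N-S(\rho)$. The function $D$ is nonnegative and convex, and $D(\rho)\leq\log(N\Tr\rho^2)$. By \eqref{eq chi}, the Holevo information of a Weyl channel is the maximum of $D$ over its outputs.

\begin{lemma}\label{lem hash}
Let $Z$ be a list of length $k\leq N$ with $\delta(Z)\leq1$. Let $M\geq1$ and $r=\lceil MN/k\rceil$, and let $U$ be a uniformly random list of length $r$. For every density operator $\rho$,
\[
\bE_U\,D\big(\Phi_U(\Phi_Z(\rho))\big)\leq60\,M^{-1/20}.
\]
\end{lemma}
\begin{proof}
The uniform measure $\mu_U$ on the list $U$ satisfies $\bE|\widehat{\mu_U}(w)|^2=1/r$ for $w\neq0$. By \eqref{eq purity} and Jensen's inequality, every state $\omega$ satisfies
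\begin{equation}\label{eq hash}
\bE_U\,D(\Phi_U(\omega))\leq\log\Big(1+\frac Nr\Tr\omega^2\Big)\leq\log\Big(1+\frac kM\Tr\omega^2\Big).
\end{equation}

By convexity we may assume that $\rho$ is pure. Let $\lambda_1\geq\dots\geq\lambda_k$ be the $k$ largest eigenvalues of $\Phi_Z(\rho)$. The others vanish, and we set $\lambda_{k+1}=0$. Then
\[
\Phi_Z(\rho)=\sum_{j=1}^kt_j\omega_j,\qquad t_j=j(\lambda_j-\lambda_{j+1}),
\]
where $\omega_j$ is the maximally mixed state on the first $j$ eigenvectors. This is a convex combination, and $\Tr\omega_j^2=1/j$.

Put $\gamma=1/20$. By convexity, \eqref{eq hash} and the inequality $\log(1+t)\leq t^\gamma/\gamma$, the expectation in the statement is at most $20M^{-\gamma}\sum_jt_j(k/j)^\gamma$. Summation by parts gives
\[
\sum_jt_jj^{-\gamma}=\sum_j\lambda_j\big(j^{1-\gamma}-(j-1)^{1-\gamma}\big)\leq\sum_j\lambda_jj^{-\gamma}.
\]
The numbers $k\lambda_j$ are the eigenvalues of $G=\Gamma_Z(\rho)$, and $\|G\|_q\leq2$. By H\"older's inequality with exponents $10/9$ and $10$,
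\[
\sum_j\lambda_j(k/j)^\gamma\leq\|G\|_q\Big(\frac1k\sum_{j=1}^k(k/j)^{1/2}\Big)^{1/10}\leq2\cdot2^{1/10}<3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo capacity}]
Choose $M\geq1$ with $60M^{-1/20}\leq\epsilon$, and then $m$ with
\begin{equation}\label{eq choice}
m\log(3/2)-2\log(2M)\geq\frac{\#B}\epsilon.
\end{equation}
Let $A=B^{n_0}$ and $Z$ be given by Corollary \ref{cor product}, and let $r=\lceil MN/k\rceil\leq2MN/k$.

Consider the group $F=V^r\times B$. Since $\hA\simeq A$, the group $A\times F$ is isomorphic to a power of $B$. For $s=(U,b)\in F$ define a Weyl channel on $L^2(A)$ by
\[
\Theta_s=\Phi_U\circ\Phi_Z\quad\text{if }b=0,\qquad\Theta_s=\Phi_U\circ\Phi_{Z^*}\quad\text{if }b\neq0.
\]
The channel $\Phi$ on $L^2(A)\otimes L^2(F)$ acts as follows. It draws $(s,\zeta)$ uniformly from $F\times\widehat F$, applies $\Theta_s$ to the first factor, and applies $W(s,\zeta)$ to the second. This is a Weyl channel on $L^2(A\times F)$.

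\smallskip
\emph{One use.} The average over $\zeta$ removes the off-diagonal blocks in the basis $\{\ket a\}_{a\in F}$. Hence every output of $\Phi$ is a convex combination of states
\[
\frac1{\#F}\sum_{s\in F}\Theta_s(\rho)\otimes\proj{a+s},
\]
where $a\in F$ and $\rho$ is a density operator on $L^2(A)$. On such a state $D$ takes the value $\bE_sD(\Theta_s(\rho))$. By Lemma \ref{lem hash} and \eqref{eq star}, this is at most $\epsilon$. Thus $\chi(\Phi)\leq\epsilon$.

\smallskip
\emph{Two uses.} Place $\Omega$ on the two copies of $L^2(A)$, and $\ket0$ on each copy of $L^2(F)$. This input is a stabilizer state. On the corresponding output, $D$ takes the value
\[
\bE_{s,s'}\,D\big((\Theta_s\otimes\Theta_{s'})(\proj\Omega)\big).
\]
Write $s=(U,b)$ and $s'=(U',b')$. With probability at least $1/\#B$, exactly one of $b,b'$ is zero. In that case, by Proposition \ref{pro criterion} and the symmetry of $\Omega$, the state $(\Theta_s\otimes\Theta_{s'})(\proj\Omega)$ has rank at most
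\[
r^2\,\#(Z+Z)\leq4M^2(2/3)^mN^2.
\]
By \eqref{eq choice}, the value of $D$ on it is at least $\#B/\epsilon$. All other terms are nonnegative, so $\chi(\Phi\otimes\Phi)\geq1/\epsilon$.

The ensemble which achieves this bound consists of the phase space shifts of the above input, and these are stabilizer states.
\end{proof}

\begin{remark}
The lists of Proposition \ref{pro random} are random, and we do not give an explicit example. The dimensions in Corollary \ref{cor product} grow like an iterated exponential of $m$. Our argument therefore leaves open whether the violation for Pauli channels can be proportional to the number of qubits.
\end{remark}

\end{document}
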